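\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{problem}[equation]{Problem}
\newtheorem{para}[equation]{}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bH}{\mathbb H}
\newcommand{\bT}{\mathbb T}\newcommand{\tX}{\widetilde X}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}\newcommand{\fB}{\mathfrak B}\newcommand{\fX}{\mathfrak X}
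\newcommand{\sw}{\mathfrak{sw}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\title[Cohen--Macaulay modules and the Casson--Walker invariant]{Rank two Cohen--Macaulay modules and the Casson--Walker invariant of surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a complex normal surface singularity whose link is a rational homology sphere. We count its indecomposable maximal Cohen--Macaulay modules of rank two, in the sense of Euler characteristic. The answer is a closed expression in the Casson--Walker invariant of the link, valid for every analytic structure. For quotient singularities it is the number given by the McKay correspondence.

For a complete intersection with integral homology sphere link, the Casson Invariant Conjecture of Neumann and Wahl holds exactly when this count is one quarter of the Milnor number. In particular, the count has this value for all singularities of splice type.

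The proof uses a non-abelian version of the weighted lattice of lattice cohomology, namely a convex weight function on a product of Bruhat--Tits trees.
\end{abstract}

\maketitle

\section{Introduction}

\begin{para}
Let $(X,o)$ be a complex normal surface singularity. Throughout the article its link $M$ is a rational homology sphere, and $H=H_1(M,\Z)$. On a good resolution let $K$ be the canonical class and $s$ the number of exceptional curves. The number $K^2+s$ depends only on $M$.

Two lattice cohomologies are attached to $(X,o)$. The topological one $\bH^*_{top,0}(M)$ \cite{N1} is a model of Heegaard Floer homology \cite{Z}. Its Euler characteristic is the normalized Seiberg--Witten invariant \cite{N2}. The analytic one $\bH^*_{an,0}(X,o)$ was introduced by \'Agoston and N\'emethi \cite{AN} and extended by N\'emethi and Schefler \cite{NS}. Its Euler characteristic is the geometric genus $p_g$.

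The pairing of these two theories goes back to the Casson Invariant Conjecture \cite{NW} and to the Seiberg--Witten Invariant Conjecture \cite{NN}. They predict that the two Euler characteristics agree for suitable analytic structures. This is true for singularities of splice type \cite{NO}, but it fails for some hypersurfaces \cite{LMN}. It cannot hold for all structures, since $p_g$ varies on a fixed topological type. So the following question remains.

\emph{Which invariant of the local ring computes the Casson invariant, or the Seiberg--Witten invariant, of the link for every analytic structure?}
\end{para}

\begin{para}
We find an answer in the category of maximal Cohen--Macaulay (equivalently, reflexive) modules over $\widehat{\cO}_{X,o}$. Those of rank one form the divisor class group, a union of $|H|$ affine spaces of dimension $p_g$. Its Euler characteristic is $|H|$. In rank two the isomorphism classes are again parametrized by a finite union of varieties. Let $n_2(X,o)$ be the Euler characteristic of the set of \emph{indecomposable} ones, see \ref{def:n2}. Let $\lambda(M)$ be the Casson--Walker invariant in Lescop's normalization, see (\ref{eq:lambda}).
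\end{para}

\begin{theorem}\label{th:main}
For every analytic structure with link $M$,
$$n_2(X,o)=-3\,|H|\,\lambda(M)-|H|^2\,\frac{K^2+s}{8}+\frac{|H|\,(|H|-1)}{4}.$$
\end{theorem}

No Gorenstein, homogeneity or genericity hypothesis is needed. An explicit version in terms of the resolution graph is (\ref{eq:graph}). One stratum of the count recovers the Seiberg--Witten invariant itself.

\begin{theorem}\label{th:triv}
Consider the indecomposable rank two bundles on a good resolution which are trivial on the reduced exceptional curve. The Euler characteristic of the set of their isomorphism classes is $eu(\bH^*_{top,0}(M))$.
\end{theorem}

\begin{corollary}\label{cor:mu}
Assume that $H=0$, and that $(X,o)$ is Gorenstein and has a smoothing with Milnor number $\mu$ and signature $\sigma$. Then
$$\mu-4\,n_2(X,o)=12\,\big(eu(\bH^*_{an,0})-eu(\bH^*_{top,0})\big)=12\,\big(\lambda(M)-\sigma/8\big).$$
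In particular, $n_2(X,o)=\mu/4$ for every singularity of splice type with $H=0$.
\end{corollary}

\begin{para}
Indecomposable reflexive modules have been classified for quotient singularities, where they correspond to irreducible representations (see e.g.\ \cite{AV,Y}), and for the other log canonical singularities \cite{Ka,DGK}. For the remaining Gorenstein singularities they move in families of unbounded dimension \cite{FR}.

The closest predecessors of Theorem \ref{th:main} concern star-shaped graphs. The Casson invariant of a Seifert homology sphere is computed by stable parabolic bundles on $\bP^1$ \cite{FS,BO,FuS}. For $x^a+y^b+z^c$ the graded rank two modules are described in \cite{KLM}. If the exponents are pairwise coprime, then $(a-1)(b-1)(c-1)/4$ is also the $SL_2(\C)$ Casson invariant of the link \cite{BC}. All these results use the circle action, which a general link does not have.
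\end{para}

\begin{para}
The article is organized as follows. Section \ref{s:prel} lists the results which we quote.

In Section \ref{s:trees} we replace the lattice of exceptional cycles by a product of trees. It carries a strongly convex weight function, whose minimum gives a canonical extension of each module to the resolution. This step follows ideas of Langton \cite{La}, Wahl \cite{W} and Chen--Sun \cite{CS}.

Section \ref{s:mass} compares the modules with bundles on the reduced exceptional curve. The indecomposable ones are then read off from the volume of a stack, in the spirit of \cite{J,S}. The decomposable ones contribute an integral of $h^1$ over the class group. We evaluate it by means of the Abel maps of Nagy and N\'emethi \cite{NaN}, and it gives one of the three copies of $\lambda(M)$.

Section \ref{s:comb} is combinatorial. The other two copies arise there from the Harder--Narasimhan recursion \cite{HN} and a reciprocity law on the graph. The proofs are completed in Section \ref{s:end}, which also contains examples.
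\end{para}

\section{Preliminaries}\label{s:prel}

\subsection{The combinatorics of the resolution}

\begin{para}
Fix a good resolution $\tX\to\operatorname{Spec}\widehat{\cO}_{X,o}$ with exceptional curve $E=\sum_{v\in\cV}E_v$. Every $E_v$ is rational and the dual graph $\Gamma$ is a tree. Write $b_v=-E_v^2$, let $\delta_v$ be the valency of $v$, and write $w\sim v$ for adjacent vertices.

Let $L=\bigoplus\Z E_v$. Its dual $L'$ has the basis $E_v^*$, where $(E_v^*,E_w)$ is $-1$ for $v=w$ and $0$ otherwise. The numbers $\ell_{vw}=-(E_v^*,E_w^*)$ are positive. The Lipman cone $\cS'$ is the monoid generated by the $E_v^*$. We identify $H$ with $L'/L$, and $r_h\in L'$ is the representative of $h\in H$ with coordinates in $[0,1)$. Set $\chi(l')=-(l',l'+K)/2$. By adjunction $(K+E,E_v)=\delta_v-2$.

The Casson--Walker invariant is given by the following formula, see \cite{NN}:
\begin{equation}\label{eq:lambda}
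-\frac{24}{|H|}\,\lambda(M)=3s-\sum_v b_v+\sum_v(\delta_v-2)\,\ell_{vv}.
\end{equation}
For $H=0$ it is Casson's invariant.

Let $\sw_h$ be the Seiberg--Witten invariant of the spin$^c$ structure determined by $K+2r_h$. We use the sign convention of \cite{AN}, so that
\begin{equation}\label{eq:sumsw}
\sum_{h\in H}\sw_h=-\lambda(M),\qquad eu(\bH^*_{top,0}(M))=\sw_0-\frac{K^2+s}8 .
\end{equation}
Define $z(l')$ by the expansion $\sum_{l'} z(l')\,\mathbf t^{l'}=\prod_v(1-\mathbf t^{E_v^*})^{\delta_v-2}$.
\end{para}

\begin{theorem}[\cite{N2}]\label{th:N}
Let $l\in L$ be such that all the numbers $-(l,E_v)$ are sufficiently large. Then
$$\sum_{a\in L,\ a\not\geq l}z(r_h+a)=\chi(r_h+l)+\sw_h-\frac{K^2+s}8 .$$
\end{theorem}

\subsection{Euler characteristics and volumes of stacks}\label{ss:stacks}

\begin{para}
The topological Euler characteristic is denoted by $e$. For a variety $Y$ set
$$[Y]=\sum_{i,j}(-1)^i\dim \operatorname{Gr}^W_jH^i_c(Y)\,q^{j/2}.$$
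Thus $[\C]=q$, and $[Y]$ takes the value $e(Y)$ at $q^{1/2}=1$. We write $t=q^{-1}$.

Let $\fX$ be an Artin stack of finite type over $\C$ with affine stabilizers. It has a finite stratification by gerbes over varieties. The sum of the Euler characteristics of these varieties is the Euler characteristic of the set of isomorphism classes of points of $\fX$.

The invariant $[\,\cdot\,]$ extends additively to such stacks, with values in $\Q(q^{1/2})$, see \cite{J}. We use the following standard consequences of the Leray spectral sequence.
\begin{enumerate}
\item[(a)] Passing to a torsor under a product $G$ of general linear groups multiplies the class by $[G]$. A map with fibres $[\C^a/\C^b]$, where $a-b$ is constant, multiplies it by $q^{a-b}$.
\item[(b)] Consider a gerbe over $Y$ whose stabilizers are extensions of $G=\C^*$ or $GL_2$ by unipotent groups of dimension $u$, with constant centre of $G$. Its class is $q^{-u}[Y]/[G]$.
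\item[(c)] Let $\iota$ be a free involution of $Y$. Consider a gerbe over $Y/\iota$ whose stabilizers are extensions of $(\C^*)^2$ by unipotent groups of dimension $u$, the two factors being exchanged by $\iota$. Its class is
$$\frac{q^{-u}}2\Big(\frac{[Y]}{(q-1)^2}+\frac{[Y]_\iota}{q^2-1}\Big).$$
Here $[Y]_\iota$ is defined as $[Y]$, with traces of $\iota$ in place of dimensions. It vanishes at $q^{1/2}=1$ by the Lefschetz formula.
\end{enumerate}
If $\fX$ is smooth, its \emph{volume} is $\langle\fX\rangle=[\fX]\,q^{-\dim\fX}$, summed over the connected components. For example, $\langle\C^*\rangle=1-t$ and $\langle GL_2\rangle=(1-t)(1-t^2)$.
\end{para}

\section{The weight function on a product of trees}\label{s:trees}

\subsection{Metrics and degrees}

\begin{para}
Let $F$ be a reflexive module of rank at most two, viewed as a vector bundle on $\tX\setminus E$. Let $V$ be its generic fibre. A \emph{norm at $v$} is a function on $V$ of the form
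$$\nu_v\Big(\sum a_if_i\Big)=\min_i\,\big(\ord_{E_v}a_i+\nu_v(f_i)\big)$$
for some basis $\{f_i\}$ and real numbers $\nu_v(f_i)$. Such a basis is called \emph{orthogonal}. The classes of the $\nu_v(f_i)$ in $\R/\Z$ are the \emph{weights} at $v$. A \emph{metric} on $F$ is a collection $\nu=(\nu_v)_{v\in\cV}$ of norms. In rank two we call $v$ \emph{central} if its two weights coincide.

The sections of $F$ with all $\nu_v\geq0$ form a reflexive, hence locally free, sheaf $\cF$ on $\tX$. Represent the weights in $[0,1)$. At a non-central vertex the larger weight defines a line subbundle $N_v\subset\cF|_{E_v}$.
\end{para}

\begin{lemma}\label{lem:frame}
Let $\cF$ be a rank two bundle on $\tX$, with line subbundles $N_v\subset \cF|_{E_v}$ for some vertices $v$. Near each point of $E$ there is a frame of $\cF$ such that every $N_v$ is spanned by a frame vector.
\end{lemma}
\begin{proof}
Only a point $E_v\cap E_w$ needs an argument. If $N_v$ and $N_w$ differ there, lift a generator of each. If they agree, they glue to a line subbundle on $E_v\cup E_w$. Then lift its generator and complete it to a frame.
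\end{proof}

\begin{para}
Hence every metric has local frames which are orthogonal for all the norms involved.

A \emph{direction at $v$} is a homogeneous line $\xi$ in the graded vector space associated with $\nu_v$. It has a parabolic degree, which we recall. Let $\xi$ be spanned by the initial form of $f\in V$. For $P\in E_v$ write $f=\sum a_if_i$ in an orthogonal frame near $P$. Let $\bar a_i$ be the leading coefficient of $a_i$ along $E_v$, taken with respect to a local equation of $E_v$. Put
$$o_P(f)=\min\big\{\ord_P\bar a_i+\nu_w(f_i)\ :\ \nu_v(a_if_i)=\nu_v(f)\big\}$$
if $P=E_v\cap E_w$, and omit the term $\nu_w(f_i)$ at the other points. This is the order at $P$ of the initial form of $f$ in the induced filtration, so it does not depend on the frame. Set
\begin{equation}\label{eq:deg}
\deg\xi=\nu_v(f)\,E_v^2+\sum_{P\in E_v}o_P(f).
\end{equation}
This does not depend on $f$, since principal divisors have degree zero on $E_v$.
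\end{para}

\begin{para}\label{p:rankone}
In rank one there is a single direction at $v$. Its degree is $(c_1(\cF)+y,E_v)$, where $y=\sum y_wE_w$ is the vector of weights in $[0,1)$. Adding $x\in L\otimes\R$ to the metric adds $(x,E_v)$ to this degree. So a rank one module $D$ has a unique metric with all degrees zero. For this metric $y=-c_1(\cF)$ is one of the cycles $r_h$. Thus the class group is
$$\Cl=\bigsqcup_{h\in H}\Pic^{-r_h}(\tX),\qquad [\Cl]=|H|\,q^{p_g}.$$
We write $h^1(D)=h^1(\tX,\cF)$ for this extension $\cF$ of $D$.
\end{para}

\subsection{The balanced metric}

\begin{definition}
A metric on a rank two module is \emph{balanced} if its determinant has all degrees zero, and every direction has degree $\leq0$.
\end{definition}

At a non-central vertex there are two directions, and the condition says that both have degree zero. At a central vertex it says that $\cF|_{E_v}$, with the flags given by the neighbouring $N_w$, is a semistable parabolic bundle of degree zero. A direct sum of two metrics as in \ref{p:rankone} is balanced.

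\begin{theorem}\label{th:bal}
Every reflexive module of rank two has exactly one balanced metric.
\end{theorem}
\begin{proof}
The metric on the determinant is fixed by \ref{p:rankone}. The norms at $v$ with this determinant form the Bruhat--Tits tree $T_v$. Its vertices are the norms for which $v$ is central. The tangent directions at a point of $T_v$ are the directions defined above. So the metrics in question form the complete CAT(0) cube complex $T=\prod_vT_v$.

\emph{Step 1. The weight function.}
A cube of $T$ is given by a bundle $\cF$ extending $F$, a subset $I\subset\cV$, and line subbundles $N_v\subset\cF|_{E_v}$ for $v\in I$. Its coordinates are $x_v\in[0,1/2]$ for $v\in I$, and we put $x_v=0$ for $v\notin I$. The frames of Lemma \ref{lem:frame} are orthogonal for all the metrics of the closed cube. There are constants $c_v$ such that $\nu_v$ takes the value $c_v+x_v$ on the vector spanning $N_v$, and the value $c_v-x_v$ on the other vector.

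By (\ref{eq:deg}), the direction of increasing $x_v$ has degree
$$g_v(x)=\text{const}-b_vx_v+\sum_{w\sim v,\ w\in I}\epsilon_{vw}x_w .$$
Here $\epsilon_{vw}=1$ if $N_v$ and $N_w$ agree at $E_v\cap E_w$, and $\epsilon_{vw}=-1$ otherwise. The direction of decreasing $x_v$ has degree $-g_v(x)$.

Since $\epsilon_{vw}=\epsilon_{wv}$, the form $-\sum_{v\in I}g_v\,dx_v$ is closed. These forms agree on common faces, because degrees are intrinsic. As $T$ is simply connected, they have a common primitive $W:T\to\R$. By construction, the derivative of $W$ in a direction $\xi$ is $-\deg\xi$.

\emph{Step 2. Convexity.}
Since $\Gamma$ is a tree, all the signs $\epsilon_{vw}$ of a cube become $+1$ after changing the signs of some coordinates. Then the Hessian of $W$ is a principal submatrix of the negative of the intersection matrix. So it is bounded below by a constant $c>0$ independent of the cube.

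Let $\xi\neq\xi'$ be two directions at the same point of $T_v$, spanned by $f$ and $f'$. Then $\nu_v(f\wedge f')=\nu_v(f)+\nu_v(f')$ and $o_P(f\wedge f')\geq o_P(f)+o_P(f')$. The determinant has degree zero, hence
\begin{equation}\label{eq:two}
\deg\xi+\deg\xi'\leq0 .
\end{equation}
A geodesic segment of $T$ passes through finitely many cubes, and its $v$-th coordinate moves with a constant speed $\rho_v$. Where it changes cubes, the slope of $W$ jumps by $-\sum_v\rho_v(\deg\xi_v+\deg\xi'_v)$. Here $\xi_v$ and $\xi'_v$ are the forward and backward directions. By (\ref{eq:two}) the jump is non-negative. Thus $W$ is strongly convex, with constant $c$, along every geodesic.

\emph{Step 3. The minimum.}
At a fixed point $\nu$ the degrees of all directions are bounded above, by (\ref{eq:two}). Therefore
$$W(\nu')\geq W(\nu)-C(\nu)\,d(\nu,\nu')+\tfrac c2\,d(\nu,\nu')^2\qquad(\nu'\in T).$$
So $W$ is lower semicontinuous and bounded below. By strong convexity a minimizing sequence is a Cauchy sequence. Hence $W$ attains its minimum at exactly one point. By convexity this point is characterized by the non-negativity of all directional derivatives, that is, by being balanced.
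\end{proof}

\begin{para}\label{p:types}
{\bf Types.} Set $\bT=(L\otimes\R)/L$. For $x\in\bT$ we have the coordinates $x_v\in\R/\Z$ and the degrees $d_v(x)=(x,E_v)\in\R/\Z$. Then $H=\{x\in\bT: d_v(x)=0\text{ for all }v\}$.

The \emph{type} $\tau$ of a rank two module consists of the weights of its balanced metric, together with the way in which orthogonal frames match them at the points $E_v\cap E_w$. Since $\Gamma$ is a tree, a type can be written as a pair $(y,y')\in\bT^2$. The pair is unique up to exchanging $y$ and $y'$ on each connected component of the set of non-central vertices. The balancing condition implies
\begin{equation}\label{eq:type}
y+y'\in H,\qquad d_v(y)=0\ \text{ whenever }\ y_v\neq y'_v .
\end{equation}
The intersection form is non-degenerate on every subgraph, so (\ref{eq:type}) has finitely many solutions, and they are torsion points.
\end{para}

\section{The volume of the stack of reflexive modules}\label{s:mass}

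\subsection{Reduction to the exceptional curve}

\begin{para}
Let $n$ be a common denominator for the solutions of (\ref{eq:type}). Let $\cX\to\tX$ be the stack obtained by taking the $n$-th root of each $E_v$, and let $\cE=\sum\cE_v$ be its reduced exceptional divisor. Vector bundles on $\cX$ are the same as modules with a metric whose weights lie in $\frac1n\Z/\Z$ \cite{Bi,Bo}. Orthogonal frames correspond to frames of eigenvectors in the orbifold charts.

The type and the balancing condition are read from the restriction to $\cE$. For a cycle $Z\geq\cE$ let $\fB_\tau(Z)$ be the stack of rank two bundles on $Z$ which are balanced of type $\tau$. It is of finite type, by the boundedness of semistable bundles. It is smooth since $H^2$ vanishes on $Z$.
\end{para}

\begin{proposition}\label{prop:red}
(a) The volume $\langle\fB_\tau(Z)\rangle$ does not depend on $Z\geq\cE$.

(b) For a suitable large $Z$, restriction is a bijection from the isomorphism classes of rank two reflexive modules of type $\tau$ to the points of $\fB_\tau(Z)$. It preserves $h^1(\mathcal End)$ of the balanced bundles, and the semisimple quotients of the endomorphism algebras.
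\end{proposition}
\begin{proof}
(a) The ideal $\mathcal J$ of $Z$ in $Z+\cE_v$ has square zero, and there are no obstructions to extending a bundle $\cF$. The extensions form a torsor under $[H^1/H^0]$ of the sheaf $\mathcal End(\cF)\otimes\mathcal J$. The difference $h^1-h^0$ is the relative dimension. Now use \ref{ss:stacks}(a).

(b) Take $A\in L_{>0}$ with $-A$ relatively ample. Apply Serre vanishing to the bounded family $\fB_\tau(A)$. We get $k$ such that
$$H^1\big(A,\mathcal Hom(\cF,\cF')(-jA)\big)=0$$
for all $j\geq k$ and all members $\cF,\cF'$. Put $Z=kA$. A bundle on $Z$ extends to all thickenings, hence to $\cX$ by the existence theorem. By the vanishing, every homomorphism over $Z$ between such extensions lifts to $\cX$, and $h^1(\mathcal End)$ is the same on $Z$ and on $\cX$. A lift of an isomorphism is an isomorphism.

By Theorem \ref{th:bal}, balanced bundles on $\cX$ and reflexive modules have the same isomorphism classes and the same automorphisms. They have the same endomorphisms too, since these are spanned by automorphisms.
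\end{proof}

\begin{definition}\label{def:n2}
For $Z$ as in \ref{prop:red}(b), $n_2(X,o)$ is the Euler characteristic of the set of indecomposable points of $\bigsqcup_\tau\fB_\tau(Z)$.
\end{definition}

Any other parametrization by algebraic families gives the same number. Indeed, a reflexive module is determined by its reduction modulo a fixed power of the maximal ideal \cite[Chapter 6]{Y}. So isomorphism is a constructible relation between any two families.

\subsection{The integral of $h^1$ over the class group}

The next statement is a combination of Theorem \ref{th:N} with the Abel maps of \cite{NaN}.

\begin{lemma}\label{lem:int}
For $h\in H$, the integral with respect to the Euler characteristic is
$$\int_{\Pic^{-r_h}(\tX)}h^1(\cL)\,de=\sw_h-\frac{K^2+s}8+\chi(r_h).$$
\end{lemma}
\begin{proof}
Write $r=r_h$ and take $l$ as in Theorem \ref{th:N}. By Grauert--Riemenschneider vanishing $h^1(\cL(-l))=0$. Hence
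\begin{equation}\label{eq:hilb}
\dim H^0(\cL)/H^0(\cL(-l))=\chi(r+l)-\chi(r)+h^1(\cL).
\end{equation}
If $a$ is the exceptional part of the divisor of a section of $\cL$, then $r+a\in\cS'$. Only finitely many $a\in L$ satisfy both $r+a\in\cS'$ and $a\not\geq l$. Choose $Z\geq l$ on $\tX$ such that $h^1(\cL(-Z))=0$ for all $\cL$, and such that $Z-a\geq E$ and $\Pic(Z-a)=\Pic(\tX)$ for all these $a$.

The left hand side of (\ref{eq:hilb}) is the Euler characteristic of the set of points of $\bP H^0(\cL|_Z)$ which do not vanish on $l$. Partition this set according to $a$. The piece belonging to $a$ consists of the sections of $\cL(-a)|_{Z-a}$ without fixed components, modulo scalars. The unipotent group $H^0(\cO^*_{Z-a})/\C^*$ acts freely on it. The quotient is the fibre over $\cL(-a)$ of the Abel map, which is defined on the space of effective Cartier divisors on $Z-a$ with Chern class $-r-a$.

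This space has Euler characteristic $z(r+a)$ \cite{NaN}. Indeed, it is an iterated affine bundle over the corresponding space for $E$. There the divisors through a node of $E$ contribute zero, and the others form a product of symmetric powers of the punctured curves $E_v$.

So the integral of the left hand side of (\ref{eq:hilb}) is $\sum_{a\not\geq l}z(r+a)$. Now apply Theorem \ref{th:N}.
\end{proof}

Summing over $h$ and using (\ref{eq:sumsw}) we obtain
\begin{equation}\label{eq:S}
S:=\int_{\Cl}h^1(D)\,de=-\lambda(M)-|H|\,\frac{K^2+s}8+\sum_{h\in H}\chi(r_h).
\end{equation}

\subsection{Separating the indecomposable modules}

Set
$$\mathcal Z(t)=(1-t)\sum_\tau\langle\fB_\tau(\cE)\rangle .$$

\begin{proposition}\label{prop:an}
As $t\to1$,
$$\mathcal Z(t)=\frac{|H|^2}{2(1-t)}+n_2(X,o)-|H|\,S+\frac{|H|}4+O(1-t).$$
\end{proposition}
\begin{proof}
By Proposition \ref{prop:red} we may replace $\cE$ by the large cycle $Z$. At a point $\cF$ the stack has dimension $h^1-h^0$, where $h^i=h^i(\mathcal End\,\cF)$. The automorphism group has class $q^{h^0}\langle G\rangle$, where $G$ is its reductive quotient. So $\cF$ is counted with the weight $t^{h^1}/\langle G\rangle$. There are three cases.

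For indecomposable modules $G=\C^*$. By \ref{ss:stacks}(b) they contribute $n_2(X,o)+O(1-t)$ to $\mathcal Z(t)$.

For $D\oplus D$ we have $G=GL_2$ and $h^1=4p_g$. The contribution is
$$\frac{|H|\,t^{3p_g}}{1-t^2}=\frac{|H|\,t^{3p_g}}{2(1-t)}+\frac{|H|}4+O(1-t).$$

Finally, take $D_1\oplus D_2$ with $D=D_1D_2^{-1}$ non-trivial in $\Cl$. Then $G=(\C^*)^2$ and $h^1=2p_g+h^1(D)+h^1(D^{-1})$. Let $\Cl_j\subset\Cl$ be the locus where $h^1(D)+h^1(D^{-1})=j$. We apply \ref{ss:stacks}(c) to the ordered pairs $(D_1,D_2)$. The trace term is $O(1-t)$, and the other term is
$$\frac{|H|\,t^{p_g}}{2(1-t)}\Big(\sum_j[\Cl_j]\,t^j-t^{2p_g}\Big).$$
Here $\sum_j[\Cl_j]\,t^j=|H|\,t^{-p_g}-2S(1-t)+O((1-t)^2)$. Hence the contribution is
$$\frac{|H|^2-|H|\,t^{3p_g}}{2(1-t)}-|H|\,S+O(1-t).$$
The sum of the three contributions is the stated expression.
\end{proof}

\section{The combinatorial computation of the volume}\label{s:comb}

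In this section we compute $\mathcal Z(t)$ from the graph.

\subsection{The local factors}

\begin{para}
For $x\in\R/\Z$ with representative $\{x\}\in[0,1)$ put $\saw x=\{x\}-\frac12$ if $x\neq0$, and $\saw0=0$. Let $B(x)=(\{x\}-\frac12)^2-\frac1{12}$ be the second Bernoulli function.

Fix a type $\tau$ satisfying (\ref{eq:type}). An edge is called \emph{central} if both of its ends are central. A bundle on $\cE$ is a collection of bundles on the $\cE_v$ together with gluing isomorphisms at the nodes. The gluings at a node form a torsor under $GL_2$ if the edge is central, and under $(\C^*)^2$ otherwise.

Let $\fB_v$ be the stack of balanced bundles on $\cE_v$ with the given weights, and set $a_v=(1-t)^2\langle\fB_v\rangle$. Let $e_0$ be the number of central edges. Since $\Gamma$ has $s-1$ edges,
\begin{equation}\label{eq:prod}
(1-t)\,\langle\fB_\tau(\cE)\rangle=\frac{(1+t)^{e_0}}{1-t}\,\prod_va_v .
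\end{equation}
At a non-central vertex $\fB_v$ classifies two line bundles of prescribed degrees. So $a_v=1$.
\end{para}

\begin{para}
Let $v$ be central, and let $\kappa=\kappa_v$ be the number of its non-central neighbours. Then $\fB_v$ is the semistable locus in the stack of rank two bundles of a fixed degree on $\bP^1$ with $\kappa$ flags. The latter stack has dimension $\kappa-4$. Summing over splitting types, its class is $(q+1)^\kappa/((q-1)^2(q^2-1))$.

An unstable bundle has a unique destabilizing line subbundle. Let $J$ be the set of flags which lie in this subbundle, and let $j$ be its ordinary degree minus that of the quotient. The corresponding stratum has class $q^{\kappa-|J|-j-1}/(q-1)^2$. For fixed $J$ the possible values of $j$ are $j_J,\,j_J+2,\dots$, for some $j_J$. Subtracting these strata gives
\begin{equation}\label{eq:av}
a_v=\sum_J\frac{t^{|J|}-t^{u_J}}{1-t^2},\qquad u_J=|J|+j_J-1 .
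\end{equation}

To find $u_J$, write $\tau$ as $(y,y')$ so that the subbundle carries the weights $y$ around $v$. Put $x=y-y'$. Twice the parabolic degree of the subbundle is $j+\sum_{w\sim v}\{x_w\}-(\kappa-|J|)$. Its least positive value is the number $\beta\in(0,2]$ with $\beta/2\equiv d_v(y)$ modulo $1$. Therefore
$$u_J=\zeta+\frac\kappa2,\qquad\text{where}\quad \zeta=\beta-1-\sum_{w\sim v}\saw{x_w}.$$
Let $\mathbf 1_v$ be $1$ if $d_v(y)=0$, and $0$ otherwise. The values of $\zeta$ for $J$ and for its complement add up to $2\cdot\mathbf 1_v$. So $\zeta$ and $\mathbf 1_v$ have the same mean over $J$. The means of $|J|$ and $|J|^2$ are $\kappa/2$ and $(\kappa^2+\kappa)/4$. With $t=\exp(-\eta)$,
$$\frac{t^a-t^u}{1-t^2}=\frac{u-a}2+\frac\eta2\Big(u-a-\frac{u^2-a^2}2\Big)+O(\eta^2).$$
Hence (\ref{eq:av}) becomes
\begin{equation}\label{eq:fv}
a_v=\frac12\sum_J(\mathbf 1_v+\eta f_v)+O(\eta^2),\qquad
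f_v=\frac\kappa8-\frac{\zeta^2}2+\Big(1-\frac\kappa2\Big)\mathbf 1_v .
\end{equation}
For non-central $v$ we put $f_v=0$.
\end{para}

\begin{para}
Suppose that $\tau$ has $s_0$ central vertices, and that its non-central vertices form $c$ components. Then $\tau$ is represented by $2^c$ pairs $(y,y')$, and each pair determines a set $J$ at every central vertex. As $\Gamma$ is a tree, these sets, taken up to complement, are independent and uniformly distributed. For the same reason $\sum_v\kappa_v+e_0=s_0+c-1$. Moreover, $\mathbf 1_v$ does not change when $J$ is replaced by its complement. So (\ref{eq:prod}) and (\ref{eq:fv}) give
\begin{equation}\label{eq:pairs}
\mathcal Z(t)=\frac1{2(1-t)}\sum_{(y,y')}\Big(1-\frac{\eta\, e_0}2\Big)\prod_v(\mathbf 1_v+\eta f_v)+O(\eta),
\end{equation}
where the sum is over the solutions of (\ref{eq:type}).
\end{para}

\subsection{The constant term}

\begin{para}
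For $v\in\cV$ consider the finite group
$$G_v=\{x\in\bT\ :\ x_v=0,\ d_w(x)=0\text{ for }w\neq v\}.$$
It is the product of the discriminant groups of the components of $\Gamma\setminus v$, and its order is $|H|\,\ell_{vv}$. Define
\begin{align*}
\Sigma_v&=\sum_{x\in G_v}\Big(\tfrac12B(d_v(x))+\sum_{w\sim v}\big(\tfrac12B(x_w)-\saw{d_v(x)}\saw{x_w}\big)\Big),\\
\Sigma_H&=\sum_{x\in H}\Big(\sum_v\tfrac{b_v}2\,B(x_v)-\sum_{\text{edges }vw}\saw{x_v}\saw{x_w}\Big).
\end{align*}
\end{para}

\begin{lemma}\label{lem:const}
We have $\mathcal Z(t)=\dfrac{|H|^2}{2(1-t)}+|H|\,\Phi+O(1-t)$, where
$$\Phi+\sum_{h\in H}\chi(r_h)=-2\lambda(M)+\frac{|H|}4+\Sigma_H-\sum_v\Sigma_v .$$
\end{lemma}
\begin{proof}
The pole in (\ref{eq:pairs}) comes from the $|H|^2$ pairs with $y,y'\in H$. The constant term has two parts.

\emph{The terms $-e_0/2$ and $(1-\kappa_v/2)\mathbf 1_v$.} They involve only pairs in $H^2$. For such a pair the central vertices are those with $x_v=0$, and $\sum_{x_v=0}\kappa_v=\sum_{x_v=0}\delta_v-2e_0$. So these terms contribute to $\Phi$ the sum
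\begin{equation}\label{eq:part1}
\frac14\sum_{x\in H}\Big(e_0(x)+\sum_{v:\,x_v=0}(2-\delta_v)\Big).
\end{equation}

\emph{The terms $\kappa_v/8-\zeta^2/2$.} For fixed $v$ the difference $x=y-y'$ runs over $G_v$. For each $x$ the element $y$ is subject to $2d_v(y)=d_v(x)$ and $d_w(y)=0$ for $w\neq v$. There are $2|H|$ solutions. Let $\beta_0\in(0,1]$ represent $d_v(x)$. Half of the solutions have $\beta=\beta_0$, and half have $\beta=\beta_0+1$. Hence the mean of $\zeta^2$ over them is
$$\frac14+\Big(\beta_0-\frac12-\sum_{w\sim v}\saw{x_w}\Big)^2 .$$
Expand the square and sum over $G_v$. We use the following four facts.
\begin{itemize}
\item $(\beta_0-\frac12)^2=B(d_v(x))+\frac1{12}$.
\item In the mixed term $\beta_0-\frac12$ can be replaced by $\saw{d_v(x)}$, by the symmetry $x\mapsto-x$.
\item The products $\saw{x_w}\saw{x_{w'}}$ with $w\neq w'$ sum to zero, since $x_w$ and $x_{w'}$ live on different factors of $G_v$.
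\item $\sum_{w\sim v}\saw{x_w}^2=\sum_{w\sim v} B(x_w)+\delta_v/12-(\delta_v-\kappa_v)/4$.
\end{itemize}
The terms with $\kappa_v$ cancel, and the contribution of $v$ to $\Phi$ is
\begin{equation}\label{eq:part2}
\frac{(\delta_v-2)\,|H|\,\ell_{vv}}{12}-\Sigma_v .
\end{equation}

Next, for $x\in H$ write $r_x=E/2+u$. Then $u_v=\saw{x_v}$ if $x_v\neq0$, and $u_v=-1/2$ otherwise. We have
$$\chi(r_x)=\chi(E/2)-\tfrac12(u,u)-\tfrac12\sum_v(\delta_v-2)u_v,\qquad \chi(E/2)=\frac{s+1}4-\frac18\sum_vb_v .$$
Sum over $H$, using $u_v^2=B(x_v)+\frac1{12}$ and the symmetry $x\mapsto -x$. The result is
$$|H|\Big(\frac{s+1}4-\frac1{12}\sum_vb_v\Big)+\Sigma_H$$
minus the sum (\ref{eq:part1}). Now add (\ref{eq:part1}) and the terms (\ref{eq:part2}), and compare with (\ref{eq:lambda}).
\end{proof}

\subsection{A reciprocity law on the graph}

The proof below is the partial fraction proof of Dedekind reciprocity (compare \cite{Sc}), applied once on each edge.

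\begin{proposition}\label{prop:rec}
$\sum_v\Sigma_v=\Sigma_H$.
\end{proposition}
\begin{proof}
For $l\in L$ write $l=\sum l_vE_v=\sum k_vE_v^*$. Then $\sum k_vx_v+\sum l_vd_v(x)=0$ on $\bT$, and all integral relations between the characters $x_v$ and $d_v$ arise in this way. Put $\Lambda_v=L\cap\Z E_v^*$, and for an edge $vw$ put $\Lambda_{vw}=L\cap(\Z E_v^*+\Z E_w^*)$.

Insert the Fourier series
$$\saw x=\sum_{k\neq0}\frac{i\exp(2\pi ikx)}{2\pi k},\qquad \tfrac12B(x)=\sum_{k\neq0}\frac{\exp(2\pi ikx)}{4\pi^2k^2},$$
and use the orthogonality of characters. Terms with a zero denominator are always omitted. Formally,
\begin{align*}
\frac{4\pi^2}{|H|}\Sigma_v&=\sum_{l\in\Lambda_v}\frac1{\ell_{vv}k_v^2}+\sum_{w\sim v}\Big(\sum_{l\in\Lambda_{vw},\ l_v=0}\frac{\ell_{vv}}{k_w^2}+\sum_{l\in\Lambda_{vw}}\frac{\ell_{vv}}{l_vk_w}\Big),\\
\frac{4\pi^2}{|H|}\Sigma_H&=\sum_v\sum_{l\in\Lambda_v}\frac{b_v}{k_v^2}+\sum_{\text{edges }vw}\ \sum_{l\in\Lambda_{vw}}\frac1{k_vk_w}.
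\end{align*}

Fix an edge $vw$ and set $\Delta=\ell_{vv}\ell_{ww}-\ell_{vw}^2$. The inverse of the matrix $(\ell_{ij})_{i,j\in\{v,w\}}$ is a Schur complement of the negative of the intersection matrix. Its off-diagonal entry is $-1$, because $\Gamma$ is a tree. Hence $\Delta=\ell_{vw}$.

The group $G_{vw}=\{x: x_v=x_w=0,\ d_u(x)=0\text{ for }u\neq v,w\}$ has order $|H|\Delta$. It is a product over the two sides of the edge, and $d_v$, $d_w$ live on different factors. So, again formally,
$$0=\frac{4\pi^2}{|H|}\sum_{x\in G_{vw}}\saw{d_v(x)}\saw{d_w(x)}=-\sum_{l\in\Lambda_{vw}}\frac\Delta{l_vl_w}.$$

We now justify the four double series on $\Lambda_{vw}$. Multiply their terms by $\exp(\varepsilon(l,l))$ and let $\varepsilon\to0^+$. This amounts to convolving the product of the two sawtooth functions with a shrinking Gaussian. The limit is the value of the product, except where both arguments vanish. There it is a constant which is an odd function of the correlation of the Gaussian.

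On $\Lambda_{vw}$ the form $-(l,l)$ is diagonal in the coordinates $(l_v,k_w)$, and also in $(l_w,k_v)$. So these two series need no correction. In the coordinates $(k_v,k_w)$ and $(l_v,l_w)$ its matrices are inverse to each other, hence the correlations are opposite. In both cases the exceptional points are the $x\in H$ with $x_v=x_w=0$. Thus the two corrections cancel in the combination
$$\Theta(l)=\frac{\ell_{vv}}{l_vk_w}+\frac{\ell_{ww}}{l_wk_v}-\frac1{k_vk_w}-\frac\Delta{l_vl_w}.$$

It follows that $\frac{4\pi^2}{|H|}\big(\sum_v\Sigma_v-\Sigma_H\big)$ equals
\begin{equation}\label{eq:diff}
\sum_v\sum_{l\in\Lambda_v}\frac{\ell_{vv}^{-1}-b_v}{k_v^2}
+\sum_v\sum_{w\sim v}\ \sum_{l\in\Lambda_{vw},\ l_v=0}\frac{\ell_{vv}}{k_w^2}
+\sum_{\text{edges }vw}\ \sum_{l\in\Lambda_{vw}}\Theta(l).
\end{equation}
Substitute $l_v=\ell_{vv}k_v+\ell_{vw}k_w$ and $l_w=\ell_{vw}k_v+\ell_{ww}k_w$. If none of $k_v,k_w,l_v,l_w$ vanishes, then $\Theta(l)=0$. On the line $l_v=0$ we get $\Theta(l)=-\ell_{vv}/k_w^2$, using $\Delta=\ell_{vw}$. These terms cancel the second sum of (\ref{eq:diff}). On the line $k_w=0$, which is $\Lambda_v$, we get $\Theta(l)=\ell_{vw}/(\ell_{vv}k_v^2)$. Since $\sum_{w\sim v}\ell_{vw}=b_v\ell_{vv}-1$, these terms cancel the first sum.
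\end{proof}

\section{Proofs of the main results. Examples}\label{s:end}

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{th:main}]
Comparing Proposition \ref{prop:an} with Lemma \ref{lem:const} gives $n_2=|H|(S+\Phi)-|H|/4$. By (\ref{eq:S}), Lemma \ref{lem:const} and Proposition \ref{prop:rec},
$$S+\Phi=-3\lambda(M)-|H|\,\frac{K^2+s}8+\frac{|H|}4 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:triv}]
These bundles are the balanced bundles of type $\tau=(0,0)$. For this type $\fB_\tau(\cE)=BGL_2$. The decomposable ones are the sums of two elements of $\Pic^0(\tX)$. Let $n^0$ be the Euler characteristic in question. The proof of Proposition \ref{prop:an}, restricted to this type, gives
$$\frac1{1-t^2}=\frac1{2(1-t)}+n^0-\int_{\Pic^0(\tX)}h^1\,de+\frac14+O(1-t).$$
So $n^0$ equals the integral. By Lemma \ref{lem:int} and (\ref{eq:sumsw}) this is $eu(\bH^*_{top,0}(M))$.
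\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mu}]
For $H=0$ we have $eu(\bH^*_{top,0})=-\lambda(M)-(K^2+s)/8$. So Theorem \ref{th:main} reads $4n_2=12\,eu(\bH^*_{top,0})+K^2+s$. By the formulae of Laufer, Durfee and Steenbrink (see \cite{NW,NN}),
$$\mu=12p_g+K^2+s,\qquad \sigma=-8p_g-K^2-s .$$
Finally, $p_g=eu(\bH^*_{an,0})$ by \cite{AN}. For splice type singularities $\lambda(M)=\sigma/8$ by \cite{NO}.
\end{proof}

\begin{para}
From $K+E=-\sum_v(\delta_v-2)E_v^*$ one gets
$$K^2+s=3s+2-\sum_vb_v-\sum_{v,w}(\delta_v-2)(\delta_w-2)\ell_{vw}.$$
Together with (\ref{eq:lambda}), this turns Theorem \ref{th:main} into
\begin{equation}\label{eq:graph}
n_2(X,o)=\frac{|H|^2}8\Big(\sum_{v,w}(\delta_v-2)(\delta_w-2)\,\ell_{vw}+\sum_v(\delta_v-2)\,\ell_{vv}\Big)-\frac{|H|}4 .
\end{equation}
\end{para}

\subsection{Examples and problems}

\begin{example}
For a cyclic quotient singularity the bracket in (\ref{eq:graph}) is $2/|H|$, so $n_2=0$. This agrees with the fact that all its reflexive modules split into summands of rank one.
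\end{example}

\begin{example}
Let $\Gamma$ be star-shaped with three legs of determinants $a,b,c$. Then (\ref{eq:graph}) gives
$$n_2=|H|\,(a-1)(b-1)(c-1)/4 .$$
For $D_m$, $E_6$, $E_7$, $E_8$ the values are $m-3$, $3$, $3$, $2$. These are the numbers of two-dimensional irreducible representations of the corresponding binary polyhedral groups, as the McKay correspondence requires.
\end{example}

\begin{example}
Take the chain with self-intersections $-2,-1,-13,-1,-2$, and attach a $(-3)$-vertex to each $(-1)$-vertex. Here $H=0$, $\lambda(M)=-2$ and $K^2+s=-8$. This graph supports three kinds of analytic structures, with geometric genera $3$, $3$ and $2$. Their analytic lattice cohomologies differ from each other and from the topological one \cite{AN}. By Theorem \ref{th:main} each of them has $n_2=7$. The complete intersection among them has $\mu=28$.
\end{example}

Our results concern Euler characteristics and rank two. We do not settle the following questions.

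\begin{problem}
Find a cohomology theory, built from the weight function $W$ over the stack of reflexive modules, whose Euler characteristic is $n_2(X,o)$. Compare it with the Heegaard Floer and the instanton Floer homology of the link.
\end{problem}

\begin{problem}
Express the analogous count in rank $r\geq3$ through known invariants of $3$-manifolds.
\end{problem}

\begin{thebibliography}{DGK}

\bibitem[AN]{AN} T. \'Agoston, A. N\'emethi, Analytic lattice cohomology of surface singularities, arXiv preprint (2021).

\bibitem[AV]{AV} M. Artin, J.-L. Verdier, Reflexive modules over rational double points, Math. Ann. 270 (1985).

\bibitem[BO]{BO} S. Bauer, C. Okonek, The algebraic geometry of representation spaces associated to Seifert fibered homology 3-spheres, Math. Ann. 286 (1990).

\bibitem[Bi]{Bi} I. Biswas, Parabolic bundles as orbifold bundles, Duke Math. J. 88 (1997).

\bibitem[BC]{BC} H. Boden, C. Curtis, The $SL_2(\C)$ Casson invariant for Seifert fibered homology spheres and surgeries on twist knots, J. Knot Theory Ramifications 15 (2006).

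\bibitem[Bo]{Bo} N. Borne, Fibr\'es paraboliques et champ des racines, Int. Math. Res. Not. (2007).

\bibitem[CS]{CS} X. Chen, S. Sun, Algebraic tangent cones of reflexive sheaves, Int. Math. Res. Not. (2020).

\bibitem[DGK]{DGK} Yu. Drozd, G.-M. Greuel, I. Kashuba, On Cohen--Macaulay modules on surface singularities, Mosc. Math. J. 3 (2003).

\bibitem[FR]{FR} J. Fern\'andez de Bobadilla, A. Romano-Vel\'azquez, Reflexive modules on normal Gorenstein Stein surfaces, their deformations and moduli, Mem. Amer. Math. Soc. (2024).

\bibitem[FS]{FS} R. Fintushel, R. Stern, Instanton homology of Seifert fibred homology three spheres, Proc. London Math. Soc. 61 (1990).

\bibitem[FuS]{FuS} M. Furuta, B. Steer, Seifert fibred homology 3-spheres and the Yang--Mills equations on Riemann surfaces with marked points, Adv. Math. 96 (1992).

\bibitem[HN]{HN} G. Harder, M. S. Narasimhan, On the cohomology groups of moduli spaces of vector bundles on curves, Math. Ann. 212 (1975).

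\bibitem[J]{J} D. Joyce, Motivic invariants of Artin stacks and `stack functions', Q. J. Math. 58 (2007).

\bibitem[Ka]{Ka} C. Kahn, Reflexive modules on minimally elliptic singularities, Math. Ann. 285 (1989).

\bibitem[KLM]{KLM} D. Kussin, H. Lenzing, H. Meltzer, Triangle singularities, ADE-chains, and weighted projective lines, Adv. Math. 237 (2013).

\bibitem[La]{La} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975).

\bibitem[LMN]{LMN} I. Luengo-Velasco, A. Melle-Hern\'andez, A. N\'emethi, Links and analytic invariants of superisolated singularities, J. Algebraic Geom. 14 (2005).

\bibitem[NaN]{NaN} J. Nagy, A. N\'emethi, The Abel map for surface singularities I. Generalities and examples, Math. Ann. 375 (2019).

\bibitem[N1]{N1} A. N\'emethi, Lattice cohomology of normal surface singularities, Publ. RIMS 44 (2008).

\bibitem[N2]{N2} A. N\'emethi, The Seiberg--Witten invariants of negative definite plumbed 3-manifolds, J. Eur. Math. Soc. 13 (2011).

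\bibitem[NN]{NN} A. N\'emethi, L. Nicolaescu, Seiberg--Witten invariants and surface singularities, Geom. Topol. 6 (2002).

\bibitem[NO]{NO} A. N\'emethi, T. Okuma, On the Casson invariant conjecture of Neumann--Wahl, J. Algebraic Geom. 18 (2009).

\bibitem[NS]{NS} A. N\'emethi, G. Schefler, Lattice homology of integrally closed submodules and Artin algebras, arXiv:2603.26189.

\bibitem[NW]{NW} W. Neumann, J. Wahl, Casson invariant of links of singularities, Comment. Math. Helv. 65 (1990).

\bibitem[S]{S} O. Schiffmann, Indecomposable vector bundles and stable Higgs bundles over smooth projective curves, Ann. of Math. 183 (2016).

\bibitem[Sc]{Sc} R. Sczech, Eisenstein cocycles for $GL_2\Q$ and values of $L$-functions in real quadratic fields, Comment. Math. Helv. 67 (1992).

\bibitem[W]{W} J. Wahl, Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities, Math. Ann. 295 (1993).

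\bibitem[Y]{Y} Y. Yoshino, Cohen--Macaulay modules over Cohen--Macaulay rings, London Math. Soc. Lecture Note Ser. 146 (1990).

\bibitem[Z]{Z} I. Zemke, The equivalence of lattice and Heegaard Floer homology, arXiv:2111.14962.

\end{thebibliography}

\end{document}
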